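\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\eps{\varepsilon}
\newcommand\TV{\operatorname{TV}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}

\title[Blowup for one-dimensional ideal MHD]{Finite time blowup of the total variation for one-dimensional ideal magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the global existence problem in $BV$ for systems of conservation laws
$$ \partial_t U + \partial_x F(U) = 0 $$
in one space dimension with a strictly convex entropy. Jenssen and others have shown that strictly hyperbolic systems without such an entropy can blow up, leaving open whether this can happen for physical systems. We show that it can. For ideal magnetohydrodynamics with any adiabatic exponent $\gamma>1$, we construct Lipschitz data of finite total variation whose solution stays bounded, away from vacuum, and in the region of strict hyperbolicity, while its total variation becomes infinite in finite time. No shock forms earlier, so these data have no global entropy solution of bounded variation. We also give explicit $3\times 3$ systems, strictly hyperbolic and with a strictly convex entropy on a convex state space, for which the amplitude or the total variation blows up. We do not settle the case of gas dynamics without a magnetic field.
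\end{abstract}

\maketitle

\section{Introduction}

We study systems of conservation laws
\begin{equation}\label{cl}
\partial_t U + \partial_x F(U) = 0,
\end{equation}
where $x\in\R$, the field $U$ takes values in an open convex set $\mathcal O\subset\R^n$, and $F\colon\mathcal O\to\R^n$ is smooth. The system is \emph{strictly hyperbolic} at a state if $DF$ has $n$ distinct real eigenvalues there. A \emph{strictly convex entropy} is a smooth function $\eta\colon\mathcal O\to\R$ with positive definite Hessian such that $D\eta\,DF=Dq$ for some function $q$. An \emph{entropy solution} on $[0,T]$ with data $U_0$ is a weak solution with these data, taking values in a compact subset of $\mathcal O$, which obeys $\partial_t\eta(U)+\partial_xq(U)\le0$ in the weak sense with initial value $\eta(U_0)$. We say that \eqref{cl} has \emph{global $BV$ existence} if, for every $T$ and all data of finite total variation with values in a compact subset of $\mathcal O$, there is an entropy solution on $[0,T]$ whose total variation $\TV(U(t))$ is essentially bounded in $t$.

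For data of small variation near a strictly hyperbolic state, global solutions of bounded variation were constructed by Glimm \cite{glimm} and, in greater generality, by Bianchini and Bressan \cite{bb}. For large data they are known only for special systems, such as isothermal gas dynamics \cite{nishida}. In the other direction, Jenssen \cite{jenssen} found strictly hyperbolic $3\times3$ systems in which waves trapped between two approaching shocks drive the amplitude or the total variation to infinity in finite time. Baiti and Jenssen \cite{bj} obtained amplitude blowup with all fields genuinely nonlinear, Jenssen and Young \cite{jy} obtained it without earlier shock formation, and Young and Szeliga \cite{ys} obtained it from small data when the hyperbolicity is not uniform. These systems were built for the purpose, and those of \cite{jenssen}, \cite{bj} have no strictly convex entropy. Whether blowup can occur in a physical system with such an entropy is a well-known question; see \cite{bressan}. For the $p$-system, Bressan, Chen and Zhang \cite{bcz} produced front tracking approximations of arbitrarily large variation, and Krupa \cite{krupa} used convex integration to produce solutions of infinite variation which are admissible in the sense of Liu. The former are not exact solutions, and the latter construction does not accommodate a strictly convex entropy.

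We answer the question using the equations of ideal magnetohydrodynamics (MHD) for plane waves in a polytropic gas. In the Lagrangian mass coordinate $x$, with the constant longitudinal magnetic field normalised to $1$, they read
\begin{equation}\label{mhd}
\begin{aligned}
\partial_t v-\partial_x u&=0, &\qquad \partial_t u+\partial_x\left(p+\tfrac12|b|^2\right)&=0,\\
\partial_t w-\partial_x b&=0, & \partial_t(vb)-\partial_x w&=0,
\end{aligned}
\end{equation}
together with the energy equation
\begin{equation}\label{energy}
\partial_tE+\partial_x\left(u\left(p+\tfrac12|b|^2\right)-\Re(\overline w b)\right)=0.
\end{equation}
Here $v>0$ is the specific volume, $u\in\R$ is the longitudinal velocity, and $w,b\in\C$ are the transverse velocity and magnetic field. The internal energy $e>0$ determines
$$ p=(\gamma-1)e/v,\qquad E=e+\tfrac12u^2+\tfrac12|w|^2+\tfrac12v|b|^2,$$
where $\gamma>1$ is fixed. This is a system of the form \eqref{cl} for $U=(v,u,w,vb,E)\in\R^7$, with $\mathcal O=\{v>0,\ e>0\}$ and the strictly convex entropy $-\log(ev^{\gamma-1})$. Wherever $b\ne0$ it is strictly hyperbolic, and each field is genuinely nonlinear or linearly degenerate; we recall the verification in Appendix \ref{structure}. Let $U_*$ be the state $v=1$, $p=1/\gamma$, $u=w=b=0$, at which the sound speed equals the Alfv\'en speed.

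\begin{theorem}[Blowup for ideal MHD]\label{main}
Let $\gamma>1$ and $\eps>0$. There is a solution $U\colon[0,1)\times\R\to\mathcal O$ of \eqref{mhd}, \eqref{energy}, Lipschitz on $[0,T]\times\R$ for every $T<1$, with the following properties.
\begin{itemize}
\item[(i)] The data $U(0)$ are constant on each side of a bounded interval, and $\TV(U(0))\le\eps$.
\item[(ii)] $U$ takes values in a compact subset of $\mathcal O\cap\{b\neq0\}$, and $|U-U_*|\le\eps$.
\item[(iii)] There are constants $C_0\ge0$ and $C_1>0$ such that
$$\TV(b(t))=C_0+C_1\log\frac1{1-t}\qquad(0\le t<1).$$
Moreover $b(t,x)$ converges as $t\to1$, for every $x\ne0$, to a function of infinite total variation.
\end{itemize}
\end{theorem}

The weak-strong uniqueness theorem of Dafermos and DiPerna \cite[\S5.2]{dafermos}, \cite{diperna} states that if \eqref{cl} has a strictly convex entropy and a Lipschitz solution on $[0,T]\times\R$ with values in a compact subset of $\mathcal O$, then every entropy solution with the same data agrees with it almost everywhere on $[0,T]\times\R$. Every entropy solution with the data of Theorem \ref{main} therefore has unbounded variation as $t\to1$. Thus \emph{global $BV$ existence fails for ideal MHD}.

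Strict hyperbolicity holds on the range of this solution, but it fails at the nearby state $U_*$, which explains why the data can be small. Our second result shows that blowup in the presence of an entropy does not need such a state.

\begin{theorem}[Blowup for strictly hyperbolic systems]\label{second}
For each of the two statements below there is a system \eqref{cl} with $n=3$ which is strictly hyperbolic and has a strictly convex entropy on all of $\mathcal O$, whose middle field is genuinely nonlinear and whose other fields are linearly degenerate, and there is a solution with data of finite variation, Lipschitz on $[0,T]\times\R$ for every $T<1$, for which the statement holds.
\begin{itemize}
\item[(i)] $|U(t,0)|\gtrsim(1-t)^{-\mu}$ for some $\mu>0$.
\item[(ii)] $U$ stays in a compact subset of $\mathcal O$, and $\TV(U(t))\to\infty$ as $t\to1$.
\end{itemize}
\end{theorem}

In case (i), weak-strong uniqueness rules out any entropy solution on $[0,1]$ in the above sense, whether of bounded variation or not. We know of no earlier example of either kind for a system with a strictly convex entropy.

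One step of our argument is modelled on Tao's construction \cite{tao} of blowup for semilinear wave systems in high dimensions. There the solution is assembled from linear waves, each launched by the forcing at one scale and arriving at the next. The nonlinearity is defined last, by using injectivity of the solution to express the forcing as a function of the field. Our waves resemble that cascade. We borrow the last step, with the pressure law as the nonlinearity, and then add a fixed point argument which makes the resulting law the polytropic one. The use of trapped waves goes back to \cite{jenssen}, and the use of a compression wave in place of shocks to \cite{jy}. The rotating self-similar ansatz below is a familiar one for other equations; see for instance \cite{cip}.

Here is a heuristic account of the exponents, which is not used in the proofs. When $b=w=0$, the gas admits a centred compression fan which travels to the left and collapses at $(t,x)=(1,0)$. On this background the second line of \eqref{mhd} is a linear wave equation for Alfv\'en waves. Let $s$ be the relative amount by which the sound speed falls short of the Alfv\'en speed, and suppose that $s$ decreases from $s_0\ll1$ at the front of the fan to $s_1\ll s_0$ at its rear. A right-moving Alfv\'en wave of amplitude $A_j$ leaving the rear forces a left-moving wave of comparable amplitude. That wave slowly overtakes the fan, and is amplified by $(s_0/s_1)^{1/\gamma}$ on the way. At the front it forces a right-moving wave which is weaker by a factor $s_0^2$, and which returns to the rear of the now much narrower fan. We thus expect
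\begin{equation}\label{loop}
A_{j+1}\approx s_0^2\,(s_0/s_1)^{1/\gamma}A_j.
\end{equation}
If $s_1\approx s_0^{2\gamma+1}$, the amplitude is the same at every scale. Infinitely many cycles occur before $t=1$, and each sheds a fixed amount of variation.

The waves act back on the fan through the magnetic pressure $\frac12|b|^2$. We take them to be circularly polarised, so that $|b|$ depends only on $x/(1-t)$. As $v$ is an injective function of this variable in the fan, the magnetic pressure is then a function of $v$, and can be absorbed into the pressure law.

\begin{remark}
The map $(t,x)\mapsto(t,X)$ with $\partial_xX=v$, $\partial_tX=u$ is bi-Lipschitz and preserves the total variation at each time. Theorem \ref{main} therefore holds in Eulerian coordinates as well, and gives plane wave solutions of the three-dimensional equations.
\end{remark}

\begin{remark}
Our data are Lipschitz but not $C^1$, and they are specially prepared; we claim neither stability nor anything about times $t>1$. The construction needs a wave that is faster than the compression in both directions, so it does not apply to the $p$-system or to the Euler equations without a magnetic field.
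\end{remark}

\subsection{Notation}
We write $X\lesssim Y$, $Y \gtrsim X$ or $X=O(Y)$ if $|X|\le CY$ for a constant $C$, which may depend on parameters already fixed. Throughout, $\tau:=1-t$. A dot denotes differentiation in a variable $y\in[0,1]$. The norm $\|\phi\|_{C^{1,1}}$ is the largest of $\sup|\phi|$, $\sup|\dot\phi|$ and the Lipschitz constant of $\dot\phi$ on $[0,1]$. We set
\begin{equation}\label{law}
p(v):=\frac{v^{-\gamma}}{\gamma},\qquad c(v):=\sqrt{-p'(v)}=v^{-\frac{\gamma+1}2},\qquad \kappa:=\frac1\gamma,\qquad\omega:=\frac1{2(\gamma+1)}.
\end{equation}

\section{A lemma on degenerate transport equations}

The pressure law that we read off from a fan will involve a derivative of that fan, so a direct iteration would lose regularity. The derivative has a small coefficient which vanishes at both edges of the fan, and the following lemma lets us invert it with no loss and no boundary condition.

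\begin{lemma}[Degenerate transport]\label{transport}
Let $J,G\colon[0,1]\to\R$ have $C^{1,1}$ norm at most $K$, with $J(0)=J(1)=0$, and let $0<\beta\le\frac1{4K}$. Then
\begin{equation}\label{tr}
\phi-\beta J\dot\phi=G
\end{equation}
has exactly one solution $\phi\in C^1([0,1])$, and $\|\phi\|_{C^{1,1}}\le4K$.
\end{lemma}

\begin{proof}
Let $\Psi_s$ be the flow of the vector field $\beta J$, which preserves $[0,1]$. Any $C^1$ solution obeys $\partial_s(e^{-s}\phi\circ\Psi_s)=-e^{-s}G\circ\Psi_s$, and hence
\begin{equation}\label{phi}
\phi=\int_0^\infty e^{-s}\,G\circ\Psi_s\ ds.
\end{equation}
This proves uniqueness. For existence, note that
$$\partial_y\Psi_s=\exp\left(\int_0^s\beta\,\dot J\circ\Psi_{s'}\ ds'\right)$$
is bounded by $e^{s/4}$, and has Lipschitz constant at most $e^{s/4}\int_0^s\frac14e^{s'/4}\,ds'\le e^{s/2}$. Thus $\|G\circ\Psi_s\|_{C^{1,1}}\le2Ke^{s/2}$, and \eqref{phi} defines a function of norm at most $4K$. It satisfies $\phi\circ\Psi_\sigma=e^\sigma\int_\sigma^\infty e^{-s}G\circ\Psi_s\,ds$, and differentiating at $\sigma=0$ gives \eqref{tr}.
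\end{proof}

\section{A solution to the linear Alfv\'en wave equation}

Given $v_0>v_1>1$ and a real function $\delta\in C^1([0,1])$, put
$$V(y):=v_0+(v_1-v_0)y,\qquad\xi(y):=c(V(y))+\delta(y).$$
We call $(v_0,v_1,\delta)$ a \emph{fan} if $\dot\xi>0$ and $0<\xi\sqrt V<1$ on $[0,1]$. It describes a wave in which $v=V(y)$ on the ray $x=\xi(y)\tau$. Every triple $(v_0,v_1,0)$ is a fan, and being a fan is an open condition.

For fields of the form $b=\tau^{-i\omega}B(y)$, $w=\tau^{-i\omega}W(y)$, the second line of \eqref{mhd} becomes
\begin{equation}\label{lin}
\dot B-\xi\dot W=i\omega W\dot\xi,\qquad \dot W-\xi\frac{d}{dy}(VB)=i\omega VB\dot\xi,
\end{equation}
or equivalently
\begin{equation}\label{lin-2}
\begin{aligned}
(1-\xi^2V)\dot B&=i\omega(W+\xi VB)\dot\xi+\xi^2B\dot V,\\
(1-\xi^2V)\dot W&=i\omega V(B+\xi W)\dot\xi+\xi B\dot V.
\end{aligned}
\end{equation}
To each fan we attach the solution of this linear system with
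\begin{equation}\label{init}
B(0)=1,\qquad W(0)=\sqrt{v_0},
\end{equation}
which is a purely left-moving wave at the front edge. The amplitude of the left-moving wave at the rear edge is
$$\mathcal E(v_0,v_1,\delta):=B(1)+W(1)/\sqrt{v_1}\in\C.$$
If $\mathcal E=0$, then waves leave the fan on both sides and none enter it.

\begin{proposition}[A fan with no incoming waves]\label{fan}
There exist $v_0^*>v_1^*>1$, with $v_0^*$ as close to $1$ as we please, such that the following hold.
\begin{itemize}
\item[(i)] $\mathcal E(v_0^*,v_1^*,0)=0$.
\item[(ii)] The differential of $(v_0,v_1)\mapsto\mathcal E(v_0,v_1,0)$ at $(v_0^*,v_1^*)$ is an isomorphism from $\R^2$ to $\C$.
\item[(iii)] The function $B$ attached to $(v_0^*,v_1^*,0)$ has no zero on $[0,1]$.
\end{itemize}
\end{proposition}

\begin{proof}
Set $m:=\xi\sqrt V$, $L:=B+W/\sqrt V$ and $R:=B-W/\sqrt V$. Then \eqref{lin-2} takes the form
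\begin{align*}
(1-m)\dot L&=i\omega\sqrt V\,\dot\xi L+\frac{\dot V}{4V}\big((3m-1)L+(1+m)R\big),\\
(1+m)\dot R&=-i\omega\sqrt V\,\dot\xi R+\frac{\dot V}{4V}\big((1-m)L-(3m+1)R\big).
\end{align*}
When $\delta=0$ we have $m=V^{-\gamma/2}$, so that $\dot V/V=-2\kappa\dot m/m$ and $\sqrt V\dot\xi=(1+\kappa)\dot m$. By \eqref{law}, $(1+\kappa)\omega=\kappa/2$. Taking $s:=1-m$ as the independent variable, we obtain
\begin{equation}\label{frob}
\begin{aligned}
s\,\partial_sL&=-\frac{i\kappa}2L+\frac{\kappa}{2(1-s)}\big((2-3s)L+(2-s)R\big),\\
s\,\partial_sR&=\frac s{2-s}\left(\frac{i\kappa}2R+\frac\kappa{2(1-s)}\big(sL-(4-3s)R\big)\right).
\end{aligned}
\end{equation}
The fan is the interval $s_1\le s\le s_0$, where $s_j:=1-v_j^{-\gamma/2}$. The conditions \eqref{init} say that $L(s_0)=2$ and $R(s_0)=0$, and we have $\mathcal E=L(s_1)$.

The system \eqref{frob} has a regular singular point at $s=0$, with leading matrix
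$$\begin{pmatrix}\lambda&\kappa\\0&0\end{pmatrix},\qquad\lambda:=\kappa\left(1-\frac i2\right).$$
The exponents $0$ and $\lambda$ do not differ by an integer. By the Frobenius theorem \cite[Chapter 4]{cl}, there is a basis of solutions $(\ell_1,r_1)$ and $s^\lambda(\ell_2,\tilde r_2)$, where the four functions are analytic near $0$ and
$$\ell_1(0)=-\kappa/\lambda,\qquad r_1(0)=1,\qquad\ell_2(0)=1,\qquad\tilde r_2(0)=0.$$
Comparing the coefficients of $s^{\lambda+1}$ and $s^{\lambda+2}$ in the second equation of \eqref{frob}, we find that $\tilde r_2=s^2r_2$ with $r_2$ analytic and $r_2(0)=\frac\kappa{4(\lambda+2)}$. In particular none of $\ell_1,r_1,\ell_2,r_2$ vanishes near $0$, and we may fix analytic branches $g_0:=\log(r_2/r_1)$ and $g_1:=\log(\ell_2/\ell_1)$ there.

For small $s_0$, our solution is therefore
\begin{equation}\label{LR}
(L,R)=C'\big((\ell_1,r_1)+Cs^\lambda(\ell_2,s^2r_2)\big),\qquad C:=-s_0^{-\lambda-2}e^{-g_0(s_0)},
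\end{equation}
where $C'\ne0$ depends smoothly on $s_0$. Writing $s_j=e^{-T_j}$, we conclude that
\begin{equation}\label{E}
\mathcal E=C'\ell_1(s_1)(1-e^\Theta),\qquad\Theta:=(\lambda+2)T_0-\lambda T_1+g_1(e^{-T_1})-g_0(e^{-T_0}).
\end{equation}

Since $\lambda$ is not real, $(T_0,T_1)\mapsto(\lambda+2)T_0-\lambda T_1$ is an isomorphism from $\R^2$ to $\C$. For a positive integer $k$, it takes the value $2\pi ik$ at
$$(T_0,T_1)=\big(2\pi k,\ 2\pi k(2\gamma+1)\big),$$
in agreement with \eqref{loop}. For large $T_0,T_1$, the remaining terms of $\Theta$ are bounded, and their differential is $O(e^{-T_0}+e^{-T_1})$. If $k$ is large, the contraction mapping theorem thus gives a solution of $\Theta=2\pi ik$ within distance $O(1)$ of this point, and $d\Theta$ is invertible at that solution. It has $0<s_1<s_0$, and $s_0\to0$ as $k\to\infty$. Claims (i) and (ii) follow from \eqref{E}.

For (iii), the identity $L(s_1)=0$ gives $C=-s_1^{-\lambda}\ell_1(s_1)/\ell_2(s_1)$. Hence \eqref{LR} yields
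$$\frac{2B}{C'}=\frac{L+R}{C'}=\left(1-\frac\kappa\lambda+O(s_0)\right)+\left(\frac s{s_1}\right)^\lambda\left(\frac\kappa\lambda+O(s_0)\right)$$
for $s_1\le s\le s_0$. Here $|(s/s_1)^\lambda|\ge1$, while $|1-\kappa/\lambda|=\frac12|\kappa/\lambda|$. So $B$ does not vanish once $k$ is large.
\end{proof}

\section{Constructing the solution}

We now prove Theorem \ref{main}. A Lipschitz solution of \eqref{mhd} with $p=p(v)$ given by \eqref{law} also solves \eqref{energy}: indeed $e=vp(v)/(\gamma-1)$ obeys $\partial_te=-p\,\partial_xu$, and \eqref{energy} follows from the chain rule. It therefore suffices to solve \eqref{mhd} with this pressure law. We first allow the law to depend on the fan.

Let $(v_0,v_1,\delta)$ be a fan with $\mathcal E=0$, and let $a>0$. Write $\xi_0:=\xi(0)$, $\xi_1:=\xi(1)$ and $\alpha_j:=v_j^{-1/2}$, so that $0<\xi_j<\alpha_j$. Define functions $y$ and $\rho$ on $[0,1)\times\R$ by
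$$(y,\rho):=\begin{cases}
\left(0,\ \min\left(1,\dfrac{\alpha_0\tau-x}{\alpha_0-\xi_0}\right)\right)&\text{if }x\le\xi_0\tau,\\[3mm]
\left(\xi^{-1}(x/\tau),\ \tau\right)&\text{if }\xi_0\tau\le x\le\xi_1\tau,\\[2mm]
\left(1,\ \min\left(1,\dfrac{\alpha_1\tau+x}{\alpha_1+\xi_1}\right)\right)&\text{if }x\ge\xi_1\tau,
\end{cases}$$
where $\xi^{-1}$ is the inverse function of $\xi$. The definitions agree on the two edges, and $\tau\le\rho\le1$. We then set
\begin{equation}\label{sol}
v:=V(y),\qquad u:=\int_0^y\xi\dot V,\qquad b:=a\rho^{-i\omega}B(y),\qquad w:=a\rho^{-i\omega}W(y).
\end{equation}
These functions are Lipschitz on $[0,T]\times\R$ for each $T<1$.

\begin{proposition}[Reading off the pressure]\label{read}
The fields \eqref{sol} solve \eqref{mhd} with $p=P(v)$, where $P\colon[v_1,v_0]\to\R$ is defined, up to an additive constant, by
\begin{equation}\label{P}
-P'(V)=\xi^2+\frac{a^2}{1-\xi^2V}\left(\xi^2|B|^2-\omega\Im(\overline BW)\frac{\dot\xi}{\dot V}\right).
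\end{equation}
\end{proposition}

\begin{proof}
As $V$ is a bijection from $[0,1]$ to $[v_1,v_0]$, the function $P$ is well defined. The fields are Lipschitz, so it is enough to check the equations almost everywhere in each of the three regions.

In the middle region, $\partial_xy=1/(\tau\dot\xi)$ and $\partial_ty=\xi/(\tau\dot\xi)$. The first equation of \eqref{mhd} holds by the definition of $u$, and the last two are \eqref{lin}. The second one reads
$$\xi^2\dot V+P'(V)\dot V+a^2\Re(\overline B\dot B)=0.$$
By the first line of \eqref{lin-2}, this is \eqref{P}.

In the outer regions $v$, $u$ and $|b|$ are constant, so the first two equations are trivial. On the left we have $\partial_tb=\alpha_0\partial_xb$, and $w=b/\alpha_0$ by \eqref{init}. On the right we have $\partial_tb=-\alpha_1\partial_xb$, and $w=-b/\alpha_1$ because $\mathcal E=0$. Since $v_j=\alpha_j^{-2}$, the last two equations hold in both cases.
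\end{proof}

Applied to the fan of Proposition \ref{fan}, this already gives blowup for a smooth pressure law which tends to \eqref{law} on $[v_1^*,v_0^*]$ as $a\to0$. To obtain \eqref{law} exactly, we bend the fan.

\begin{proposition}[Recovering the polytropic law]\label{fix}
Let $v_0^*,v_1^*$ be as in Proposition \ref{fan}. For every sufficiently small $a>0$ there is a fan $(v_0,v_1,\delta)$ with $\mathcal E=0$ for which $P'=p'$ on $[v_1,v_0]$. As $a\to0$, this fan converges to $(v_0^*,v_1^*,0)$ in $\R^2\times C^1([0,1])$.
\end{proposition}

\begin{proof}
The coefficients of the linear system for $(\dot B,\dot W)$ given by \eqref{lin-2}, viewed as elements of $C^0([0,1])$, depend smoothly on the fan $(v_0,v_1,\delta)\in\R^2\times C^1([0,1])$. So do $B$, $W$ and $\mathcal E$. By Proposition \ref{fan}(i), (ii) and the implicit function theorem, there are $r>0$ and continuous functions $v_0(\delta),v_1(\delta)$ on the ball $\|\delta\|_{C^1}\le r$, with $v_j(0)=v_j^*$, such that $(v_0(\delta),v_1(\delta),\delta)$ is a fan with $\mathcal E=0$. Let
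$$\mathcal K:=\{\delta:\ \|\delta\|_{C^{1,1}}\le r\},$$
which is a compact convex subset of $C^1([0,1])$. To each $\delta\in\mathcal K$ we attach this fan and its functions $V,\xi,B,W$.

Since $\xi^2-c(V)^2=(\xi+c(V))\delta$ and $\dot\xi=\dot\delta+c'(V)\dot V$, formula \eqref{P} shows that the requirement $-P'(V)=c(V)^2$ is equivalent to
\begin{equation}\label{delta}
\delta-a^2J_\delta\dot\delta=a^2G_\delta,
\end{equation}
where
\begin{align*}
J_\delta&:=\frac{\omega\Im(\overline BW)}{(1-\xi^2V)(\xi+c(V))\dot V},\\
G_\delta&:=J_\delta\,c'(V)\dot V-\frac{\xi^2|B|^2}{(1-\xi^2V)(\xi+c(V))}.
\end{align*}
These functions do not depend on $a$. By \eqref{init} and $\mathcal E=0$, the product $\overline BW$ is real at both endpoints. Hence $J_\delta(0)=J_\delta(1)=0$.

By compactness of $\mathcal K$, the denominators above are bounded away from zero uniformly in $\delta\in\mathcal K$. The coefficients of \eqref{lin-2} are uniformly Lipschitz, so $B$ and $W$ are uniformly bounded in $C^{1,1}$. As $\dot V$ is constant and $\dot\xi$ does not appear in $J_\delta$ or $G_\delta$, there is a constant $K$ with
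$$\|J_\delta\|_{C^{1,1}},\ \|G_\delta\|_{C^{1,1}}\le K\qquad\text{for all }\delta\in\mathcal K.$$

Suppose that $4Ka^2\le\min(1,r)$. By Lemma \ref{transport}, the equation $\phi-a^2J_\delta\dot\phi=G_\delta$ has a unique $C^1$ solution $\phi_\delta$, and $\delta\mapsto a^2\phi_\delta$ maps $\mathcal K$ to itself. This map is continuous in $C^1$. Indeed, if $\delta_k\to\delta$, then $J_{\delta_k}\to J_\delta$ and $G_{\delta_k}\to G_\delta$ uniformly. The sequence $\phi_{\delta_k}$ is precompact in $C^1$, and each of its limit points solves the equation for $\phi_\delta$, so it converges to $\phi_\delta$.

Schauder's theorem now provides a fixed point, that is, a solution of \eqref{delta}. It obeys $\|\delta\|_{C^{1,1}}\le4Ka^2$, which gives the last claim.
\end{proof}

To finish the proof of Theorem \ref{main}, we take $v_0^*$ close to $1$, then take $a$ small, and form the fields \eqref{sol} from the fan of Proposition \ref{fix}. By Proposition \ref{read} they solve \eqref{mhd} with the law \eqref{law}, and hence also \eqref{energy}.

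At $t=0$ we have $\rho\equiv1$, so the data are constant on each side of $[\xi_0,\xi_1]$. At all times $v$ and $u$ are monotone in $x$, with $1<v\le v_0$ and $|u|\le v_0-v_1$. As $a\to0$, the functions $B,W$ converge in $C^1$ to those of Proposition \ref{fan}. Thus $b$ and $w$ are $O(a)$, as is their initial variation. By Proposition \ref{fan}(iii), we also have $|b|\ge a\min|B|>0$. This proves (i) and (ii).

For (iii), fix $t$. The middle region contributes $a\TV(B)$ to the variation of $b$. In each outer region $\rho$ runs monotonically between $\tau$ and $1$, so $b$ turns through the angle $\omega\log(1/\tau)$, on a circle of radius $a$ or $a|B(1)|$. Therefore
$$\TV(b(t))=a\TV(B)+a\omega\,(1+|B(1)|)\log\frac1{1-t}.$$
Finally, $b(t,x)$ converges as $t\to1$ for each $x\ne0$. For small negative $x$ the limit is $a\,(|x|/(\alpha_0-\xi_0))^{-i\omega}$, which has infinite variation. Theorem \ref{main} is proved.

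\section{Strictly hyperbolic systems of three equations}

We turn to Theorem \ref{second}. Here we are free to design the flux, and we arrange that the waves do not act back on the fan at all. The letters $u,\rho,\ell$ are given new meanings in this section.

Let $N(u)$ be a smooth family of real symmetric $2\times2$ matrices on an open interval $I$, with $N'$ positive definite and $\det N<0$. Consider the system
\begin{equation}\label{tri}
\partial_tu+\partial_x\frac{u^2}2=0,\qquad\partial_th+\partial_x\big(uh-N(u)N'(u)^{-1}h\big)=0
\end{equation}
for $U=(u,h)\in I\times\R^2$. It has the triangular form used in \cite{jenssen}; the particular form of the coefficient matrix is what produces an entropy. We write $z:=N'(u)^{-1}h$.

\begin{lemma}[Hyperbolicity and entropy]\label{ent}
The system \eqref{tri} is strictly hyperbolic on $I\times\R^2$. Its middle field is genuinely nonlinear and the other two are linearly degenerate. The function $\eta:=\frac12u^2+\frac12z\cdot N'(u)z$ is an entropy, and its Hessian in $(u,h)$ is positive definite wherever $z\cdot N'''(u)z<2$.
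\end{lemma}

\begin{proof}
The Jacobian of the flux is block triangular. Its eigenvalues are $u$ and $u-\sigma_\pm(u)$, where $\sigma_\pm$ are the eigenvalues of the symmetric matrix $(N')^{-1/2}N(N')^{-1/2}$. These have opposite signs since $\det N<0$. The eigenvectors for $u-\sigma_\pm(u)$ have zero $u$ component and the remaining eigenvector does not, which gives the claims about the fields.

For Lipschitz solutions, given the first equation in \eqref{tri}, the second is equivalent to
\begin{equation}\label{z}
N'(u)(\partial_tz+u\,\partial_xz)=N(u)\,\partial_xz.
\end{equation}
Taking the inner product with $z$, and using $\partial_tu+u\partial_xu=0$ once more, we see that $\eta$ is an entropy with flux $\frac13u^3+\frac12z\cdot(uN'-N)z$. The second derivative of $\eta$ in a direction $(\tilde u,\tilde h)$ equals
$$\tilde u^2\left(1-\tfrac12z\cdot N'''z\right)+(\tilde h-\tilde uN''z)\cdot(N')^{-1}(\tilde h-\tilde uN''z),$$
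and the last claim follows.
\end{proof}

Suppose that $\mu\in\C$, $\sigma>0$, $[-\ell,\ell]\subset I$, and that $Z\colon[-\ell,\ell]\to\C^2$ is a nonzero solution of
\begin{equation}\label{Z}
NZ'+\mu N'Z=0,\qquad N(\pm\ell)Z(\pm\ell)=\pm\sigma N'(\pm\ell)Z(\pm\ell).
\end{equation}
In analogy with \eqref{sol}, set
\begin{equation}\label{sol-2}
\begin{gathered}
u:=\max\left(-\ell,\min\left(\ell,-\frac x\tau\right)\right),\qquad\rho:=\min\left(1,\ \tau+\frac{\max(|x|-\ell\tau,0)}\sigma\right),\\
z:=\Re\big(\rho^{-\mu}Z(u)\big).
\end{gathered}
\end{equation}
Then $u$ solves the Burgers equation. For $|x|<\ell\tau$, equation \eqref{z} follows from the differential equation in \eqref{Z}. In the outer region where $u=\pm\ell$ we have $\partial_t\rho+u\partial_x\rho=\pm\sigma\partial_x\rho$, and \eqref{z} follows from the boundary conditions in \eqref{Z}. Thus \eqref{sol-2} gives a solution of \eqref{tri} which is Lipschitz on $[0,T]\times\R$ for $T<1$, and whose data have finite variation. It remains to choose $N$ and solve \eqref{Z}. Let $D:=\operatorname{diag}(1,-1)$, and let $e_1,e_2$ be the standard basis.

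\begin{proof}[Proof of Theorem \ref{second}(i)]
Take $I:=(-\frac{21}{20},\frac{21}{20})$, $\mathcal O:=I\times\R^2$ and
$$N(u):=\begin{pmatrix}5u-u^3&3+u^2\\3+u^2&3u\end{pmatrix}.$$
Then $\det N=-4u^4+9u^2-9<0$. The matrix $N'$ has lower right entry $3$ and determinant $15-13u^2$, so it is positive definite on $I$. Also $N'''=\operatorname{diag}(-6,0)$, so by Lemma \ref{ent} the entropy is strictly convex on all of $\mathcal O$.

For real $\mu$, let $Z$ solve $NZ'+\mu N'Z=0$ on $I$ with $Z(0)=e_1$. When $\mu=0$ we have $Z\equiv e_1$, and
$$\det(NZ,N'Z)=(u^2-1)(u^2+15),\qquad N(1)e_1=2N'(1)e_1.$$
The determinant changes sign at $u=1$. Hence for small $\mu>0$ there are $\ell$ near $1$ and $\sigma$ near $2$ with $N(\ell)Z(\ell)=\sigma N'(\ell)Z(\ell)$. From $DN(-u)D=-N(u)$ and uniqueness we get $Z(-u)=DZ(u)$, which gives the boundary condition at $-\ell$. So \eqref{Z} holds, and the solution \eqref{sol-2} has $h(t,0)=5(1-t)^{-\mu}e_1$.
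\end{proof}

\begin{proof}[Proof of Theorem \ref{second}(ii)]
Let $\theta>0$ solve $\theta\tanh\theta=3\pi/4$, and put
$$k:=\frac{\sqrt2}{\sinh\theta},\qquad A:=\begin{pmatrix}1&k\\k&-1\end{pmatrix},\qquad N(u):=e^{uA}De^{uA}.$$
Then $\det N=-1$. Since $AD+DA$ is twice the identity, $N'=2e^{2uA}$ is positive definite. By Lemma \ref{ent}, the entropy is strictly convex on $\mathcal O:=\{|u|<2,\ |h|<r\}$ for some $r>0$.

We take $\ell:=3\pi/8<2$, $\sigma:=1/2$ and $\mu:=-\frac i2\coth\theta$. With $\psi:=\theta+i\pi/4$, one checks that
\begin{equation}\label{psi}
k\sinh\psi=1-2\mu,\qquad\chi:=2\ell k\cosh\psi=\psi+\frac{i\pi}2.
\end{equation}
In terms of $Y:=e^{uA}Z$, problem \eqref{Z} reads
$$Y'=MY,\qquad M:=k\begin{pmatrix}\sinh\psi&1\\1&-\sinh\psi\end{pmatrix},\qquad Y(-\ell)\in\C e_2,\quad Y(\ell)\in\C e_1.$$
As $M^2$ is $k^2\cosh^2\psi$ times the identity, the second component of $e^{2\ell M}e_2$ is
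$$\cosh\chi-\tanh\psi\,\sinh\chi=\frac{\cosh(\chi-\psi)}{\cosh\psi},$$
which vanishes by \eqref{psi}. Thus \eqref{Z} has a nonzero solution.

Since $\mu$ is purely imaginary, the solution \eqref{sol-2} is bounded. After multiplying $Z$ by a small constant, it stays in a compact subset of $\mathcal O$. For $x<-\ell\tau$, the field $h$ is a fixed nonzero real vector multiplied by $\cos(|\mu|\log\rho+\vartheta)$, for some constant $\vartheta$, and $\rho$ ranges over $(\tau,1]$. Hence $\TV(h(t))\to\infty$ as $t\to1$.
\end{proof}

\appendix

\section{Entropy and characteristic speeds of ideal MHD}\label{structure}

We verify the classical facts about \eqref{mhd}, \eqref{energy} that were quoted in the introduction. In the conserved variables $(v,u,w,h,E)$, with $h:=vb$, the internal energy
$$e=E-\tfrac12u^2-\tfrac12|w|^2-\frac{|h|^2}{2v}$$
is concave on $\{v>0\}$, so $\mathcal O$ is convex. Smooth solutions obey $\partial_te=-p\,\partial_tv$, so $\eta=-\log e-(\gamma-1)\log v$ is an entropy with zero flux. Its Hessian is
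$$\frac{(de)^2}{e^2}-\frac{D^2e}e+(\gamma-1)\frac{(dv)^2}{v^2},$$
a sum of three non-negative forms. In a null direction the third gives $dv=0$, the second then gives $du=dw=dh=0$, and the first gives $dE=0$. So the Hessian is positive definite.

Now let $b\ne0$, and write $c^2=\gamma p/v$. There is a linearly degenerate field of speed $0$. An eigenvector with speed $\lambda\ne0$ has $d\eta=0$, $du=-\lambda\,dv$, $db=-\lambda\,dw$, and
$$(1-\lambda^2v)\,db=\lambda^2b\,dv,\qquad(\lambda^2-c^2)\,dv+\Re(\overline b\,db)=0.$$
If $dv=0$, we obtain the two Alfv\'en fields $\lambda^2=1/v$, which are linearly degenerate. Otherwise $\Lambda=\lambda^2$ is a root of the quadratic
$$Q(\Lambda):=(\Lambda-c^2)(1-\Lambda v)+\Lambda|b|^2.$$
Since $Q(0)<0<Q(1/v)$ and $Q(\Lambda)\to-\infty$ as $\Lambda\to\infty$, there is one root in $(0,1/v)$ and one in $(1/v,\infty)$. The seven speeds are thus distinct. At either root, the derivative of $Q$ at fixed $\Lambda$ along the eigenvector with $dv=1$ is
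$$(\gamma+1)\frac{c^2}v(1-\Lambda v)+\frac{3\Lambda^2|b|^2}{1-\Lambda v}\ne0,$$
so the four remaining fields are genuinely nonlinear.

\begin{thebibliography}{99}

\bibitem{bj} P. Baiti, H. K. Jenssen, \emph{Blowup in $L^\infty$ for a class of genuinely nonlinear hyperbolic systems of conservation laws}, Discrete Contin. Dynam. Systems \textbf{7} (2001), 837--853.

\bibitem{bb} S. Bianchini, A. Bressan, \emph{Vanishing viscosity solutions of nonlinear hyperbolic systems}, Ann. of Math. \textbf{161} (2005), 223--342.

\bibitem{bressan} A. Bressan, \emph{Open questions in the theory of one dimensional hyperbolic conservation laws}, in: Nonlinear conservation laws and applications, IMA Vol. Math. Appl. \textbf{153}, Springer, 2011, 1--22.

\bibitem{bcz} A. Bressan, G. Chen, Q. Zhang, \emph{On finite time BV blow-up for the p-system}, Comm. Partial Differential Equations \textbf{43} (2018), 1242--1280.

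\bibitem{cip} M. Cadiot, A. D. Ionescu, S. Palasek, \emph{Finite-time blow-up for the real-valued defocusing energy-supercritical NLW}, arXiv:2610.06678.

\bibitem{cl} E. A. Coddington, N. Levinson, \emph{Theory of ordinary differential equations}, McGraw-Hill, 1955.

\bibitem{dafermos} C. M. Dafermos, \emph{Hyperbolic conservation laws in continuum physics}, fourth edition, Springer, 2016.

\bibitem{diperna} R. J. DiPerna, \emph{Uniqueness of solutions to hyperbolic conservation laws}, Indiana Univ. Math. J. \textbf{28} (1979), 137--188.

\bibitem{glimm} J. Glimm, \emph{Solutions in the large for nonlinear hyperbolic systems of equations}, Comm. Pure Appl. Math. \textbf{18} (1965), 697--715.

\bibitem{jenssen} H. K. Jenssen, \emph{Blowup for systems of conservation laws}, SIAM J. Math. Anal. \textbf{31} (2000), 894--908.

\bibitem{jy} H. K. Jenssen, R. Young, \emph{Gradient driven and singular flux blowup of smooth solutions to hyperbolic systems of conservation laws}, J. Hyperbolic Differ. Equ. \textbf{1} (2004), 627--641.

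\bibitem{krupa} S. G. Krupa, \emph{Finite time BV blowup for Liu-admissible solutions to $p$-system via computer-assisted proof}, preprint, 2024.

\bibitem{nishida} T. Nishida, \emph{Global solution for an initial boundary value problem of a quasilinear hyperbolic system}, Proc. Japan Acad. \textbf{44} (1968), 642--646.

\bibitem{tao} T. Tao, \emph{Finite time blowup for high dimensional nonlinear wave systems with bounded smooth nonlinearity}, arXiv:1603.01908.

\bibitem{ys} R. Young, W. Szeliga, \emph{Blowup with small BV data in hyperbolic conservation laws}, Arch. Ration. Mech. Anal. \textbf{179} (2006), 31--54.

\end{thebibliography}

\end{document}
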